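\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.3in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\rank}{rank}

\title{Generic Irreducibility of Kneading Polynomials for the Mandelbrot Set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for almost every critically periodic parameter of large period on a principal vein of the Mandelbrot set, every nonzero eigenvalue of the Markov matrix is a root of unity or a Galois conjugate of the growth rate. For almost every real parameter of period $n$, the kneading polynomial is irreducible and the growth rate has degree exactly $n-1$. To do this, we prove an unconditional irreducibility theorem for random integer polynomials which have a fixed reduction modulo $2$ and arbitrarily small positive entropy. It applies in particular to independent $\pm1$ coefficients with any bias, in all large degrees.
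\end{abstract}

\maketitle

\section{Introduction}

A postcritically finite polynomial $f_c(z)=z^2+c$ acts on its Hubbard tree as a Markov map. The leading eigenvalue $\lambda(c)$ of the transition matrix $M_c$ is the \emph{growth rate} of $f_c$, and $\log\lambda(c)$ is its \emph{core entropy}. W.~Thurston \cite{Thu14} asked which algebraic integers occur as growth rates. His plots of their Galois conjugates for real $c$ led to the \emph{Thurston set} and the \emph{Master Teapot}, studied in \cite{Tio20}, \cite{BDLW21}, \cite{LW19}, \cite{Wu26}.

Two sets of numbers are attached to each parameter. The arithmetic question concerns the Galois conjugates of $\lambda(c)$, while kneading theory describes the eigenvalues of $M_c$. Lindsey, Tiozzo and Wu \cite{LTW} use the eigenvalues to build a teapot for every principal vein, and they conjecture that the Galois conjugates would give the same closed set. To pass from eigenvalues to conjugates one has to know which kneading polynomials are irreducible, a question raised in \cite{Tio20}. The tool used in \cite{Tio20}, \cite{BDLW21} and \cite{LW19} is an Eisenstein argument due to Poonen, which applies when the period is a power of two.

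In this paper we compare the two sets for individual parameters, without taking closures. We show that in every large period they agree, apart from trivial eigenvalues, for all but a vanishing proportion of parameters.

\subsection{Eigenvalues and Galois conjugates}

We call a critically periodic parameter a \emph{center}. Let $\mathcal V_{p/q}$ be the principal vein of the $p/q$-limb. For $c_*\in\mathcal V_{p/q}$, let $\mathcal C_n(c_*)$ be the set of centers of exact period $n$ which lie on the vein between the main cardioid and $c_*$. A nonnegative matrix is \emph{primitive} if one of its powers is positive.

\begin{theorem}\label{T:vein}
Let $c_*$ be the tip of $\mathcal V_{p/q}$, or a center on $\mathcal V_{p/q}$ for which $M_{c_*}$ is primitive. There is $\kappa>0$ such that, for all large $n$, the following hold for all but a proportion $\exp(-\kappa n/(\log n)^6)$ of the parameters $c\in\mathcal C_n(c_*)$:
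\begin{enumerate}
\item every nonzero eigenvalue of $M_c$ is a root of unity or a Galois conjugate of $\lambda(c)$;
\item the degree of $\lambda(c)$ over $\mathbb Q$ is at least $n-n/(\log n)^6$.
\end{enumerate}
\end{theorem}

Taking $c_*$ to be the tip gives a statement about the whole vein. The other choices of $c_*$ reach lower levels of the teapot, which contain only an exponentially small part of the centers. Some exceptional parameters must be allowed, since the polynomial of a tuned center factors \cite[\S9]{LTW}.

\subsection{Real parameters}

The Milnor--Thurston kneading polynomial $K_c$ of a real center of period $n$ has degree $n-1$ and coefficients $\pm1$. In this case we can also exclude the roots of unity.

\begin{theorem}\label{T:real}
Among the real centers of period $n$, the proportion for which $K_c$ is irreducible over $\mathbb Q$ and $\lambda(c)$ has degree exactly $n-1$ is $1-O(n^{-1/2}(\log n)^2)$.
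\end{theorem}

\subsection{Random polynomials}

Both results come from a theorem in which no dynamics appears. It uses three features of kneading polynomials: their coefficients are bounded, they are all congruent modulo $2$, and they can be modified independently at many places.

\begin{definition}\label{D:family}
Let $H\ge1$ and $0<\delta<1$. An \emph{$(H,\delta)$-family of degree $n$} is a family of integer polynomials
$$P_\omega(x)=P_0(x)+2w(x)\sum_{t\in S}\omega_tx^t,\qquad \omega\in\{0,1\}^S,$$
all of whose coefficients have absolute value at most $H$, where:
\begin{enumerate}
\item $w\in\Z[x]$ has degree at most $H$ and has an odd coefficient;
\item $S\subseteq\{1,\dots,n-1-\deg w\}$ and $|S|\ge\delta n$;
\item $P_0$ is monic of degree $n$, $P_0(0)\neq0$, and the coefficient of $x^j$ in $P_0$ is odd for some $j\le\sqrt n$.
\end{enumerate}
We always choose $\omega$ uniformly at random.
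\end{definition}

\begin{theorem}\label{T:random}
Given $H$ and $\delta$, there are $\kappa>0$ and $n_0$ such that the following holds for every $(H,\delta)$-family of degree $n\ge n_0$. With probability at least $1-\exp(-\kappa n/(\log n)^6)$, we have $P_\omega=FC$ in $\Z[x]$, where $F$ is monic and irreducible of degree greater than $n-n/(\log n)^6$, and each irreducible factor of $C$ is cyclotomic or divides $w$.
\end{theorem}

\begin{corollary}\label{C:iid}
Let $\nu$ be a finitely supported probability measure on $\Z$. Suppose that its support contains an odd number, and contains two numbers whose difference is $2$ modulo $4$. Let $a_0,\dots,a_{n-1}$ be independent with law $\nu$. Conditionally on $a_0\ne0$, the polynomial $x^n+a_{n-1}x^{n-1}+\dots+a_0$ is irreducible with probability $1-O_\nu(n^{-1/2}(\log n)^2)$.
\end{corollary}

The corollary covers every law with support $\{-1,1\}$, and every finitely supported law whose support contains three consecutive integers.

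This kind of problem goes back to a conjecture of Odlyzko and Poonen \cite{OP93} on polynomials with coefficients $0$ and $1$. Konyagin \cite{Kon99} showed that such polynomials rarely have factors of small degree. Breuillard and Varj\'u \cite{BV19} proved irreducibility for general laws, assuming the Riemann hypothesis for Dedekind zeta functions. Without that hypothesis, Bary-Soroker, Koukoulopoulos and Kozma \cite{BKK23} treated, among other laws, the uniform ones on at least $35$ consecutive integers. Bary-Soroker, Hokken, Kozma and Poonen \cite{BHKP} treated fair signs along special sequences of degrees, making use of the fixed reduction modulo $2$.

Our starting point is an observation of Ljunggren \cite{Lju60} (see also \cite{FS99}). If $P=AB$ and $B^*$ is $B$ with its coefficients reversed, then $Q=AB^*$ has the same sum of squared coefficients as $P$. A form of Hensel's lemma makes $Q$ depend on $\omega$ in a $2$-adically analytic way. We show that an integer function with this property and with bounded mean square has a Hessian of bounded rank modulo $2$. On the other hand, the Hessian of $Q$ contains a convolution, which forces its rank to be large.

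\begin{remark}
We recall a recent announcement, which we have not been able to verify, that reversing a factor and counting residues modulo $2$ and $4$ settles the Odlyzko--Poonen conjecture. We do not claim the idea of combining reversal with such congruences, nor priority for fair signs if that count has been adapted to them. A direct count of residues needs a family of nearly $2^n$ polynomials. The set $\mathcal C_n(c_*)$ has about $\lambda(c_*)^n$ elements, and $\lambda(c_*)$ can be arbitrarily close to $1$. The rank argument is designed for such thin families. It does not apply to coefficients in $\{0,1\}$.
\end{remark}

\subsection*{Structure of the paper}
Section \ref{S:background} recalls the kneading theory of principal veins. Section \ref{S:large}, the main part of the paper, rules out factors of large degree. In Section \ref{S:small} we rule out factors of small degree by Konyagin's method, and prove Theorem \ref{T:random} and Corollary \ref{C:iid}. Theorem \ref{T:vein} is proved in Section \ref{S:veins}, and Theorem \ref{T:real} in Section \ref{S:real}.

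%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Background on principal veins and kneading theory}\label{S:background}

\subsection{Hubbard trees}
We follow \cite[\S2.2, \S7]{LTW}. For postcritically finite $c\in\mathcal V_{p/q}$, the Hubbard tree is a star with $q$ branches which meet at a fixed point $\alpha_c$. The critical point $0$ divides one branch into an outer arc $I_0$ and the arc $I_1=[0,\alpha_c]$. The other branches are $I_2=[\alpha_c,c]$ and $I_3,\dots,I_q$. The map $f_c$ is injective on each of these arcs, and
$$f_c(I_0)\subseteq I_0\cup I_1\cup I_2,\qquad f_c(I_j)=I_{j+1}\ \ (1\le j<q),\qquad f_c(I_q)=I_0\cup I_1 .$$
We take $M_c$ to be the matrix of the partition cut out by $\alpha_c$ and the orbit of $0$. At the tip, this partition is $I_0,\dots,I_q$ and the first inclusion is an equality, so $M_c$ is primitive.

\subsection{Kneading polynomials}
Define affine maps of $\Z[x]$ by
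$$G_0(X)=x(X+2),\qquad G_1(X)=G_2(X)=-xX,\qquad G_j(X)=xX\ \ (3\le j\le q).$$
For a word $\mathbf i=i_1\dots i_{n-1}$ in the symbols $0,\dots,q$, set
$$G_{\mathbf i}=G_{i_{n-1}}\circ\dots\circ G_{i_1},\qquad P^{\mathbf i}(x)=1+G_{\mathbf i}(x).$$
The polynomial $P^{\mathbf i}$ has degree $n$, leading coefficient $\pm1$ and constant term $1$. Its other coefficients lie in $\{0,\pm2\}$.

For a center $c$ of period $n>q$, let $\mathbf i(c)$ list the arcs which contain $f_c(0),\dots,f_c^{n-1}(0)$. Then $P^{\mathbf i(c)}$ is the \emph{principal vein kneading polynomial} of \cite[\S7.2]{LTW}; we have only translated the coordinate $X$ by $1$ and written out each first return step by step. For example, the center of period $4$ on $\mathcal V_{1/3}$ has word $230$ and polynomial $1+2x-x^4$.

\begin{theorem}[{\cite[Theorem 1.2 and \S7.3]{LTW}}]\label{T:LTW}
Every eigenvalue of $M_c$ of modulus greater than $1$ is a root of $P^{\mathbf i(c)}$.
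\end{theorem}

\subsection{Binary itineraries}\label{ss:binary}
The first return map $\widehat f_c$ to $I_0\cup I_1\cup I_2$ is unimodal. We code its orbits by writing $0$ for $I_0$ and $1$ for $I_1\cup I_2$, and we stop with the symbol $*$ on reaching the critical point. The \emph{kneading sequence} is the itinerary of the critical value.

A binary itinerary which ends in $*$, or has infinitely many zeros, determines the itinerary under $f_c$ by a rule that does not depend on $c$. Indeed, each maximal block of ones must stand for visits to $\dots,I_1,I_2,I_1,I_2$, and each visit to $I_2$ is followed under $f_c$ by $I_3,\dots,I_q$.

Itineraries are compared at their first difference, using $0<*<1$ after an even number of ones and the opposite order otherwise. A sequence is \emph{maximal} if it is at least as large as all its shifts. We use the following standard facts; see \cite{MT88} and \cite[Part II]{CE80}. They are transferred from the real line to $\mathcal V_{p/q}$ by the Branner--Douady surgery \cite{BD88}, \cite[\S8]{LTW}.
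\begin{itemize}
\item[(K1)] Kneading sequences give an order preserving bijection from the centers on $\mathcal V_{p/q}$ outside the main cardioid to the maximal words $W*$ beginning with $1$. At most one center of each period has zero entropy.
\item[(K2)] If $W*$ is maximal, so are $(W0)^\infty$ and $(W1)^\infty$. Conversely, if $\varepsilon\in\{0,1\}$ and $(W\varepsilon)^\infty$ is maximal of exact period $|W|+1$, then $W*$ is maximal.
\item[(K3)] No itinerary of $\widehat f_c$ exceeds its kneading sequence. Every maximal word $W*$ which begins with $1$ and does not exceed the kneading sequence is an itinerary of $\widehat f_c$.
\end{itemize}
To see the converse in (K2), suppose that a proper suffix $W'*$ exceeds $W*$. Then $W'\varepsilon$ is a prefix of $W$ with an even number of ones. Cancelling it from $W'\varepsilon(W\varepsilon)^\infty\le(W\varepsilon)^\infty$ shows that $(W\varepsilon)^\infty$ is at most its shift by $|W'|+1$, and so equals it. This contradicts the assumption on the period.

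%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Factors of large degree}\label{S:large}

In this section and the next, we fix an $(H,\delta)$-family of degree $n$ and put
$$k_0=n/(\log n)^6.$$
All constants depend only on $H$ and $\delta$, and $n$ is assumed to be large in terms of them. This section proves the following.

\begin{theorem}\label{T:large}
There is $\kappa>0$ such that, for $k_0\le k\le n/2$, the probability that $P_\omega$ has a factor of degree $k$ in $\Z[x]$ is at most $2^{-\kappa k}$.
\end{theorem}

\noindent\textbf{Setup.} We fix such a $k$ and use the following notation.
\begin{itemize}
\item A bar denotes reduction modulo $2$. All the $P_\omega$ have the same reduction $\overline P$.
\item For a polynomial $B$ of degree at most $k$, we write $B^*(x)=x^kB(1/x)$.
\item We identify $\{0,1\}^S$ with $\F^S$, and define an injective linear map $\iota:\F^S\to\F[x]$ by $\iota(\xi)=\overline w\sum_t\xi_tx^t$. Thus
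\begin{equation}\label{E:iota}
(P_\omega-P_{\omega'})/2\equiv\iota(\omega+\omega')\pmod 2.
\end{equation}
\item For $S'\subseteq S$ we view $\F^{S'}$ as a subspace of $\F^S$, and write $E(S')=\iota(\F^{S'})$.
\end{itemize}

\subsection{Divisors modulo two}

\begin{lemma}\label{L:divisors}
The polynomial $\overline P$ has at most $2^{o(k)}$ divisors of degree $k$.
\end{lemma}

\begin{proof}
For any fixed $\tau>0$, their number is at most $2^{\tau k}\prod_\pi(1-2^{-\tau\deg\pi})^{-1}$, where $\pi$ runs over the irreducible divisors of $\overline P$. At most $2\sqrt n$ of these have degree at most $\frac12\log_2n$. There are at most $n$ others, and each contributes a factor $\exp(O(n^{-\tau/2}))$. So the product is $\exp(O_\tau(\sqrt n+n^{1-\tau/2}))$, which is $2^{o(k)}$ since $k\ge k_0$. As $\tau$ is arbitrary, the lemma follows.
\end{proof}

\begin{lemma}\label{L:window}
If $g$ divides $\overline P$ and $S'\subseteq S$, then the image of $E(S')$ in $\F[x]/(g)$ has dimension at least $\frac{|S'|}{2n}\deg g-\sqrt n$.
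\end{lemma}

\begin{proof}
Write $g=x^jg_1$ with $g_1(0)=1$. Then $j\le\sqrt n$ by Definition \ref{D:family}, and we may assume that $e=\deg g_1$ is positive. Some interval of $e$ consecutive integers contains at least $|S'|e/(2n)$ elements of $S'$. The corresponding monomials are independent modulo $g_1$, because $x$ is invertible modulo $g_1$. Multiplication by $\overline w$ on $\F[x]/(g_1)$ has a kernel of dimension at most $H$. Hence the image has dimension at least $|S'|(\deg g-\sqrt n)/(2n)-H$, which is enough.
\end{proof}

\subsection{The second derivative of a reversed factorization}\label{ss:derivative}

We first select two sets of directions. By Roth's theorem \cite{Rot53}, there is $N$ such that every subset of density at least $\delta/2$ in an interval of length $N$ contains a three-term arithmetic progression. Cut $\{1,\dots,n\}$ into intervals of length $N$. The set $S$ has density at least $\delta/2$ in a positive proportion of them. Choose a progression in each of these, and keep those with the most frequent difference $s\le N$. Splitting them into two halves, we obtain a constant $0<\delta_1<1$, disjoint sets $S_1,S_2\subseteq S$, and sets $S_1',S_2'$ with
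$$S_i'+\{0,s,2s\}\subseteq S_i,\qquad |S_i'|\ge\delta_1n .$$
Put $U=E(S_1)$ and $V=E(S_2)$. We fix the constants
$$\delta_2=\frac{\delta_1}8,\quad \delta_3=\frac{\delta_2^2}8,\quad d=2+\Big\lceil\frac{4H^2}{\delta_2}\Big\rceil,\quad \kappa_1=\frac{\delta_3}{4^{d+1}d^2},\quad \gamma=\frac{\kappa_1}{4d},$$
and set $m=\lfloor\gamma k\rfloor$. Note that $m\le\delta_2k$.

Until the end of \S\ref{ss:rank}, fix a factorization
\begin{equation}\label{E:ab}
\overline P=ab,\qquad \deg b=k,\qquad \deg\gcd(a,b)\le m .
\end{equation}
Let $\mathcal Z$ be the space of pairs $(\alpha,\beta)\in\F[x]^2$ with $\deg\alpha<n-k$ and $\deg\beta<k-m$. Define
$$\Lambda(\alpha,\beta)=\alpha b+a\beta .$$
This map is injective on $\mathcal Z$: if $\alpha b=a\beta$, then $\beta$ is divisible by $b/\gcd(a,b)$, whose degree is at least $k-m$. Choose a linear left inverse $u\mapsto(\alpha_u,\beta_u)\in\mathcal Z$, defined on all polynomials $u$ of degree less than $n$. We define a symmetric bilinear map by
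\begin{equation}\label{E:R}
R(u,v)=\alpha_u\beta_v^*+\alpha_v\beta_u^*+\alpha_hb^*+a\beta_h^*,\qquad\text{where } h=\alpha_u\beta_v+\alpha_v\beta_u .
\end{equation}
Its values have degree at most $n$. It plays the role of the second derivative of $AB\mapsto AB^*$.

Given $\xi_1,\dots,\xi_d\in\F^{S_1}$ and $\xi_{d+1},\dots,\xi_{2d}\in\F^{S_2}$, write $u_i=\iota(\xi_i)$. For $0\le l\le n$, let $N_l$ be the $d\times d$ matrix over $\F$ whose $(i,j)$ entry is the coefficient of $x^l$ in $R(u_i,u_{d+j})$. We will bound the ranks of these matrices from above and from below.

\subsection{Reducibility forces small rank}

\begin{definition}
A set $\mathcal B\subseteq\F^S$ is \emph{coherent} if for each $\omega\in\mathcal B$ one can choose a factorization $P_\omega=A_\omega B_\omega$ into monic integer polynomials, with $\overline{A_\omega}=a$ and $\overline{B_\omega}=b$, so that the coefficients of $x^{k-m},\dots,x^{k-1}$ in $B_\omega$ are independent of $\omega$ modulo $2^{2d}$.
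\end{definition}

\begin{proposition}\label{P:low}
Let $\mathcal B$ be coherent. Suppose that, for some $\omega$, the point $\omega(z)=\omega+\sum_iz_i\xi_i$ lies in $\mathcal B$ for every $z\in\{0,1\}^{2d}$. Then
\begin{equation}\label{E:low}
\sum_{l=0}^n\rank N_l\le H^2(n+1).
\end{equation}
\end{proposition}

\begin{proof}
Write $P(z)=A(z)B(z)$ for the chosen factorization of $P_{\omega(z)}$, and put $Q(z)=A(z)B(z)^*$. Every function $X:\{0,1\}^{2d}\to\Z[x]$ has a unique expansion
$$X(z)=\sum_{J\subseteq\{1,\dots,2d\}}X[J]\prod_{i\in J}z_i,\qquad X[J]\in\Z[x],$$
and $(XY)[J]=\sum_{J_1\cup J_2=J}X[J_1]Y[J_2]$. Call $X$ \emph{regular} if $2^{|J|}$ divides $X[J]$ for all $J$. Sums and products of regular functions are regular. For each $t\in S$, the function $1-2\omega_t(z)$ is, up to sign, a product of some of the functions $1-2z_i$. Hence $P$ is regular.

\smallskip
\emph{Step 1: $A$ and $B$ are regular.} For $J\ne\emptyset$, the polynomial $X[J]$ is an integer combination of values of $X$ whose weights sum to zero. Therefore $A[J]$ and $B[J]$ are even, $\deg A[J]<n-k$, and the coefficients of $B[J]$ in degrees at least $k-m$ are divisible by $2^{2d}$. It follows that
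\begin{equation}\label{E:inZ}
\text{if $r<2d$ and $2^r$ divides $A[J]$ and $B[J]$, then $2^{-r}(A[J],B[J])\bmod 2\in\mathcal Z$.}
\end{equation}
We now use induction on $|J|\ge1$. Let $1_J$ be the indicator vector of $J$. In the formula for $(AB)[J]$, the terms with $J_1\ne J$ and $J_2\ne J$ are divisible by $2^{|J|}$. Since $P$ is regular, the remaining terms satisfy
$$A[J]\,B(1_J)+\big(A(1_J)-A[J]\big)\,B[J]\equiv0\pmod{2^{|J|}} .$$
Suppose that the largest power of two dividing both $A[J]$ and $B[J]$ is $2^r$, with $r<|J|$. Divide the congruence by $2^r$ and reduce modulo $2$. By \eqref{E:inZ} we obtain a nonzero element of $\mathcal Z$ in the kernel of $\Lambda$, which is impossible. So $A$ and $B$ are regular, and hence so is $Q$.

\smallskip
\emph{Step 2: the terms of order two.} We drop the braces from small sets $J$. We have
$$P[i]\equiv A[i]B[\emptyset]+A[\emptyset]B[i]\pmod4 .$$
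By \eqref{E:iota} and \eqref{E:inZ}, the pair $\frac12(A[i],B[i])$ therefore reduces to $(\alpha_{u_i},\beta_{u_i})$. Let $i\le d<j$. Since $S_1$ and $S_2$ are disjoint, $P[i,j]=0$. Thus
$$A[i,j]B[\emptyset]+A[\emptyset]B[i,j]+A[i]B[j]+A[j]B[i]\equiv0\pmod 8 .$$
By \eqref{E:inZ} again, $\frac14(A[i,j],B[i,j])$ reduces to $(\alpha_h,\beta_h)$, where $h=\alpha_{u_i}\beta_{u_j}+\alpha_{u_j}\beta_{u_i}$. Expanding $Q=AB^*$ modulo $8$ in the same way gives
\begin{equation}\label{E:hessian}
\tfrac14Q[i,j]\equiv R(u_i,u_j)\pmod 2 .
\end{equation}

\smallskip
\emph{Step 3: Parseval's identity.} Let $Q_l(z)\in\Z$ be the coefficient of $x^l$ in $Q(z)$, and consider its Fourier--Walsh expansion
$$Q_l(z)=\sum_J\widehat Q_l(J)\prod_{i\in J}(1-2z_i).$$
By regularity, $Q_l$ is a multilinear integer polynomial in the variables $2z_i$. So every $\widehat Q_l(J)$ is an integer. The coefficient of $z_iz_j$ in $Q_l$ is $4\sum_{J\ni i,j}\widehat Q_l(J)$. By \eqref{E:hessian}, $N_l$ is then a sum of matrices of rank at most one, one for each $J$ with $\widehat Q_l(J)\ne0$. Consequently
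$$\rank N_l\le\sum_J\widehat Q_l(J)^2=4^{-d}\sum_zQ_l(z)^2 .$$
For each $z$, the polynomials $Q(z)$ and $P(z)$ have the same modulus on the unit circle. They therefore have the same sum of squared coefficients, and this is at most $H^2(n+1)$. Summing over $l$ gives \eqref{E:low}.
\end{proof}

\subsection{Random directions have large rank}\label{ss:rank}

For $\mu=(\mu_l)\in\F^{\{0,\dots,n\}}$, let $\mu R$ be the bilinear form on $U\times V$ obtained by composing $R$ with the functional $\sum c_lx^l\mapsto\sum\mu_lc_l$.

\begin{proposition}\label{P:high}
There is a set $L\subseteq\{0,\dots,n-1\}$ with $|L|\ge\delta_2n/2$ such that $\rank(\mu R)\ge\delta_3k$ for every nonzero $\mu$ supported on $L$.
\end{proposition}

\begin{proof}
\emph{Step 1: removing the terms which involve $h$.} Let $y=x^s$, and let $\mathcal Z_0$ be the space of pairs $(\alpha,\beta)$ with $(y^2\alpha,y^2\beta)\in\mathcal Z$. Put
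$$U_0=E(S_1')\cap\Lambda(\mathcal Z_0),\qquad V_0=E(S_2')\cap\Lambda(\mathcal Z_0).$$
These have codimension at most $m+4s$ in $E(S_1')$ and $E(S_2')$. For $u\in U_0$ and $j\in\{0,1,2\}$ we have $y^ju\in U$ and
$$\alpha_{y^ju}=y^j\alpha_u,\qquad \beta_{y^ju}=y^j\beta_u,\qquad \beta^*_{y^ju}=y^{-j}\beta_u^* .$$
The same holds for $V_0$ and $V$. So for $u\in U_0$ and $v\in V_0$, the pairs $(y^2u,v)$ and $(yu,yv)$ give the same polynomial $h$ in \eqref{E:R}. Therefore
\begin{equation}\label{E:tilde}
\widetilde R(u,v):=R(y^2u,v)+R(yu,yv)=(y^2+1)\,\alpha_u\beta_v^*+(1+y^{-2})\,\alpha_v\beta_u^* .
\end{equation}
By its definition, $\mu\widetilde R$ has rank at most $2\rank(\mu R)$ on $U_0\times V_0$.

\smallskip
\emph{Step 2: making the first product dominate.} If $u\in U_0$ and $\alpha_u=0$, then $a$ divides $u$. If $\beta_u=0$, then $b$ divides $u$. Lemma \ref{L:window} thus gives
\begin{align}
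\dim\{\alpha_u:u\in U_0\}&\ge\tfrac12\delta_1(n-k)-\sqrt n-m-4s\ge\delta_2n,\label{E:dima}\\
\dim\{\beta_u^*:u\in U_0\}&\ge\tfrac12\delta_1k-\sqrt n-m-4s\ge\delta_2k.\label{E:dimb}
\end{align}
Also $\dim U_0\ge2\delta_2n$. For nonzero $u\in U_0$, let $\sigma(u)=\deg\alpha_u-\deg\beta_u^*$, with $\deg0=-\infty$. For an integer $\Delta$, define
$$D(\Delta)=\{\deg\alpha_u:\sigma(u)\ge\Delta\},\qquad D'(\Delta)=\{\deg\beta_u^*:\sigma(u)\le\Delta\},$$
where $u$ runs over the nonzero elements of $U_0$. We claim that
\begin{equation}\label{E:echelon}
|D(\Delta+1)|+|D'(\Delta)|=\dim U_0 .
\end{equation}
Indeed, order the monomials of a pair $(\alpha_u,\beta_u^*)$ by giving $x^j$ the weight $j$ in the first entry and the weight $j+\Delta+\frac12$ in the second. The number of distinct leading monomials in a subspace equals its dimension, and the two terms in \eqref{E:echelon} count the leading monomials in the two entries.

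By \eqref{E:dima}, $|D(-n)|\ge\delta_2n$. Let $\Delta_U$ be the largest integer in $[-n,n]$ with $|D(\Delta_U)|\ge\delta_2n$. Then $|D'(\Delta_U)|\ge\delta_2k$. This follows from \eqref{E:echelon} if $\Delta_U<n$, and from \eqref{E:dimb} if $\Delta_U=n$.

Define $\Delta_V$ in the same way from $V_0$. As $R$ is symmetric, we may exchange the roles of $U$ and $V$ and assume that $\Delta_U\ge\Delta_V$. Let $D_1$ be the set $D(\Delta_U)$ for $U_0$, and let $D_2$ be the set $D'(\Delta_V)$ for $V_0$. For $i\in D_1$ choose $u^{(i)}\in U_0$ with $\deg\alpha_{u^{(i)}}=i$ and $\sigma(u^{(i)})\ge\Delta_U$. For $j\in D_2$ choose $v^{(j)}\in V_0$ with $\deg\beta^*_{v^{(j)}}=j$ and $\sigma(v^{(j)})\le\Delta_V$. For each of these pairs $(u,v)$ we have $\deg(\alpha_v\beta_u^*)\le\deg(\alpha_u\beta_v^*)$. So \eqref{E:tilde} gives
\begin{equation}\label{E:degree}
\deg\widetilde R(u^{(i)},v^{(j)})=i+j+2s<n .
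\end{equation}

\smallskip
\emph{Step 3: triangular submatrices.} Let $r(l)$ be the number of $(i,j)\in D_1\times D_2$ with $i+j+2s=l$, and set
$$L=\{l:r(l)\ge\delta_2|D_2|/4\}.$$
We have $r(l)\le|D_2|$ and $\sum_{l<n}r(l)=|D_1||D_2|\ge\delta_2n|D_2|$. Hence $|L|\ge\delta_2n/2$.

Let $\mu\neq0$ be supported on $L$, and let $l$ be the smallest element of its support. Then $\mu$ vanishes on polynomials of degree less than $l$, and equals $1$ on polynomials of degree exactly $l$. List the pairs counted by $r(l)$ as $(i_1,j_1),(i_2,j_2),\dots$ with $i_1<i_2<\cdots$. By \eqref{E:degree}, the matrix of $\mu\widetilde R$ on the vectors $u^{(i_1)},u^{(i_2)},\dots$ and $v^{(j_1)},v^{(j_2)},\dots$ is triangular, with ones on the diagonal. Therefore
$$\rank(\mu R)\ge r(l)/2\ge\delta_2^2k/8=\delta_3k. \qedhere$$
\end{proof}

\begin{corollary}\label{C:rare}
Choose $\xi_1,\dots,\xi_d\in\F^{S_1}$ and $\xi_{d+1},\dots,\xi_{2d}\in\F^{S_2}$ uniformly and independently. Then \eqref{E:low} holds with probability at most $2^{-4^d\kappa_1k}$.
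\end{corollary}

\begin{proof}
Let $e=\lfloor\delta_3k/(2d^2)\rfloor$, and partition $L$ into blocks of size between $e$ and $2e$. Fix a block $L'$. We regard $(N_l)_{l\in L'}$ as a random vector in a space of dimension $d^2|L'|\le\delta_3k$ over $\F$.

A nonzero linear functional of this vector has the form $\sum_{i,j}(\mu_{ij}R)(u_i,u_{d+j})$, where all the $\mu_{ij}$ are supported on $L'$ and one of them is nonzero. Condition on all the vectors other than the corresponding $u=u_i$ and $v=u_{d+j}$. The functional becomes $(\mu_{ij}R)(u,v)$ plus an affine function of $u$ and an affine function of $v$. It is equidistributed as a function of $v$ unless $u$ lies in a certain affine subspace of codimension $\rank(\mu_{ij}R)$. By Proposition \ref{P:high}, every nontrivial Fourier coefficient of the law of $(N_l)_{l\in L'}$ is thus at most $2^{-\delta_3k}$ in absolute value. By Fourier inversion, this law is at most twice the uniform one.

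The kernel of a uniform $d\times d$ matrix $N$ has expected size less than $2$, so $2^{-\rank N}$ has expectation at most $2^{1-d}$. Markov's inequality now gives
$$\mathbb P\Big(\sum_{l\in L'}\rank N_l\le(d-2)|L'|\Big)\le2\cdot2^{-|L'|}.$$
Since $(d-2)|L|\ge2H^2n\ge H^2(n+1)$, inequality \eqref{E:low} forces this event for at least one block. Its probability is therefore at most $n2^{1-e}\le2^{-\delta_3k/(4d^2)}=2^{-4^d\kappa_1k}$.
\end{proof}

\subsection{Counting the factorizations}

The two estimates are joined by the usual Cauchy--Schwarz count of parallelepipeds, as in \cite{Gow01}.

\begin{lemma}\label{L:coherent}
For any factorization as in \eqref{E:ab}, a coherent set has density at most $2^{-\kappa_1k}$ in $\F^S$.
\end{lemma}

\begin{proof}
Let $X\subseteq\F^S$ have density $\rho$, and let $\xi$ be uniform in a subspace. The expected density of $X\cap(X+\xi)$ is the mean square of the densities of $X$ in the cosets of that subspace, so it is at least $\rho^2$. Apply this $2d$ times, with Jensen's inequality, to a coherent set $\mathcal B$ of density $\rho$. We find that, for uniform $\omega$ and $\xi_1,\dots,\xi_{2d}$, all the points $\omega(z)$ lie in $\mathcal B$ with probability at least $\rho^{4^d}$. Proposition \ref{P:low} and Corollary \ref{C:rare} give $\rho^{4^d}\le2^{-4^d\kappa_1k}$.
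\end{proof}

\begin{proof}[Proof of Theorem \ref{T:large}]
Fix any factorization $\overline P=ab$ with $\deg b=k$, and let $g=\gcd(a,b)$. Let $X$ be the set of $\omega$ for which it lifts to a factorization of $P_\omega$ into monic integer polynomials.

Suppose first that $\deg g\le m$. Choose a lift for each $\omega\in X$, and sort the lifts by the $m$ coefficients appearing in the definition of coherence. This divides $X$ into at most $2^{2dm}\le2^{\kappa_1k/2}$ coherent sets. By Lemma \ref{L:coherent}, $X$ has density at most $2^{-\kappa_1k/2}$.

Suppose next that $\deg g>m$, so that $\deg g\ge\gamma k$. If $P_\omega=AB$ and $P_{\omega'}=A'B'$ are two lifts, then
$$\frac{P_\omega-P_{\omega'}}2=\frac{A-A'}2\,B+A'\,\frac{B-B'}2 .$$
By \eqref{E:iota}, $g$ divides $\iota(\omega+\omega')$. By Lemma \ref{L:window}, $X$ has density at most $2^{\sqrt n-\delta\gamma k/2}$.

In both cases the density is exponentially small in $k$. By Lemma \ref{L:divisors}, there are only $2^{o(k)}$ choices of $(a,b)$.
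\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Factors of small degree}\label{S:small}

Here we adapt the method of \cite{Kon99}. Let $\mathsf M$ denote the Mahler measure. Recall that if an integer polynomial $B$ divides a nonzero $P$ in $\Z[x]$, then $\mathsf M(B)$ is at most the Euclidean norm of the coefficients of $P$. We use three further results.
\begin{itemize}
\item A polynomial $B$ of degree $k$ satisfies $|\operatorname{disc}B|\le k^k\mathsf M(B)^{2k-2}$ \cite{Mah64}.
\item There is an absolute constant $c_0>0$ with the following property. If $\beta\ne0$ is an algebraic integer of degree $k$ which is not a root of unity, then its minimal polynomial $B$ satisfies $\log\mathsf M(B)\ge c_0(\log 3k)^{-3}$ \cite{Dob79}.
\item For such a $\beta$, there are at most $\log_2k$ primes $r$ for which $\beta^r$ has degree less than $k$ \cite{Dob79}.
\end{itemize}

\begin{proposition}\label{P:small}
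There is $\kappa>0$ such that, with probability at least $1-\exp(-\kappa n/(\log n)^4)$, every irreducible factor of $P_\omega$ of degree at most $k_0$ is cyclotomic or divides $w$.
\end{proposition}

\begin{proof}
We first count the monic irreducible polynomials of degree $k$ which divide some $P_\omega$. Each has Mahler measure at most $H\sqrt{n+1}$. If $B$ and $B'$ are two distinct ones, then
$$1\le\operatorname{Res}(B,B')^2\le|\operatorname{disc}(BB')|\le(2k)^{2k}\big(H^2(n+1)\big)^{4k}<n^{8k}.$$
If they were congruent modulo $n^4$, their resultant would be divisible by $n^{4k}$. So there are at most $n^{4k}$ such polynomials of degree $k$, and $\exp(O(n/(\log n)^5))$ of degree at most $k_0$.

Fix one of them, $B$, which is not cyclotomic and does not divide $w$. Let $\beta$ be a root of $B$; it is nonzero since $P_0(0)\ne0$. By the results of \cite{Dob79} and Chebyshev's bound on the number of primes, there is a prime $r=O((\log n)^4)$ such that $\mathsf M(B)^r>\sqrt n$ and $\beta^r$ has the same degree as $\beta$. The minimal polynomial of $\beta^r$ then has measure $\mathsf M(B)^r$. Hence $\beta^r$ is not a root of any nonzero polynomial with at most $n$ terms and coefficients in $\{0,\pm1\}$.

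Choose a residue class modulo $r$ which contains at least $\delta n/r$ elements of $S$, and fix the bits $\omega_t$ outside it. As $w(\beta)\ne0$, at most one choice of the remaining bits gives $P_\omega(\beta)=0$. So $B$ divides $P_\omega$ with probability at most $2^{-\delta n/r}$. Summing over $B$ proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:random}]
Sum Theorem \ref{T:large} over $k$. Outside an event of the required probability, $P_\omega$ has no factor of degree in $[k_0,n/2]$, hence none of degree in $[k_0,n-k_0]$. If all its irreducible factors had degree less than $k_0$, a product of some of them would have degree in $[k_0,2k_0]$. So one irreducible factor has degree greater than $n-k_0$. Proposition \ref{P:small} applies to the others.
\end{proof}

\begin{lemma}\label{L:cyclo}
If $w$ is constant, then $P_\omega$ has a cyclotomic factor with probability $O(n^{-1/2}(\log n)^2)$.
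\end{lemma}

\begin{proof}
Let $\zeta$ be a root of unity of order $j$, with $\varphi(j)\le n$. Choose a real linear functional on $\mathbb C$ which vanishes at no power of $\zeta$. The Littlewood--Offord inequality \cite{Erd45}, applied to the image of $P_\omega(\zeta)$, gives $\mathbb P(P_\omega(\zeta)=0)=O(n^{-1/2})$.

Next, some interval of $\varphi(j)$ consecutive integers contains at least $\delta\varphi(j)/2$ elements of $S$, and the corresponding powers of $\zeta$ are independent over $\mathbb Q$. So the same probability is at most $2^{-\delta\varphi(j)/2}$. Use the first bound for $j$ up to a large multiple of $(\log n)^2$. For larger $j$ use the second, together with $\varphi(j)\ge\sqrt{j/2}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:iid}]
Let $r$ and $r+2w$ lie in the support of $\nu$, with $w$ odd. Write $\nu=\rho\nu_1+(1-\rho)\nu_2$, where $0<\rho<1$, the measure $\nu_1$ is uniform on $\{r,r+2w\}$, and $\nu_2$ is a probability measure. Sample $a_1,\dots,a_{n-1}$ by first choosing between $\nu_1$ and $\nu_2$, and let $S$ be the set of indices where $\nu_1$ is chosen. Condition on $S$ and on the coefficients outside $S$. This determines the parity of every coefficient. Apart from an event whose probability is exponentially small in $\sqrt n$, we have $|S|\ge\rho n/2$ and $a_j$ is odd for some $j\le\sqrt n$. We then have an $(H,\rho/2)$-family, with $H$ depending only on $\nu$. Apply Theorem \ref{T:random} and Lemma \ref{L:cyclo}.
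\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Irreducibility along principal veins}\label{S:veins}

We now prove Theorem \ref{T:vein}. We compare centers with paths in the Markov graph of $c_*$, and then divide these paths into $(H,\delta)$-families.

\medskip
\noindent\textbf{Setup.} Write $f=f_{c_*}$, $M=M_{c_*}$ and $\lambda_*=\lambda(c_*)>1$. Constants may depend on $c_*$. Let $\Gamma$ be the graph whose vertices are the Markov intervals of $f$, with an edge $v\to v'$ when $f(v)\supseteq v'$. The \emph{label} of a path $v_1\to\dots\to v_{j+1}$ of length $j$ is the word $i_1\dots i_j$ with $v_r\subseteq I_{i_r}$. Since $f$ is injective on each $I_i$, a path is determined by its label and its last vertex.

\subsection{Centers and paths}

\begin{lemma}\label{L:centers}
Let $n$ be large.
\begin{enumerate}
\item The words $\mathbf i(c)$, for $c\in\mathcal C_n(c_*)$, are distinct, and each is the label of a path of length $n-1$ in $\Gamma$.
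\item There is $\kappa>0$, independent of $n$, such that $|\mathcal C_n(c_*)|\ge\kappa\lambda_*^n/n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The words are distinct by (K1). The kneading sequence of $c$ does not exceed that of $c_*$; at the tip, the latter is the largest sequence $10^\infty$. By (K3), it is the binary itinerary of a point under $\widehat f_{c_*}$. By \S\ref{ss:binary}, the itinerary of this point under $f$ begins with $\mathbf i(c)$, and its orbit follows a path with this label.

(2) Since $M$ is primitive, there are $(1+o(1))\lambda_*^n$ closed paths of length $n$. Each is followed by a periodic point of $f$. Only boundedly many are followed by an endpoint of a Markov interval, since such a point and the first vertex determine the path. Each label comes from boundedly many closed paths, and $O(\lambda_*^{n/2})$ labels are powers of shorter words. So, up to shifts, $f$ has at least a constant times $\lambda_*^n/n$ periodic itineraries of exact period $n$.

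For $n>q$, each of the corresponding binary itineraries contains both symbols, and it determines the itinerary under $f$. Write its largest shift as $(W\varepsilon)^\infty$, of exact period $|W|+1$; this shift begins with $10$. By (K1) and (K2), $W*$ is the kneading sequence of a center $c$ on the vein. By the rule of \S\ref{ss:binary}, $c$ has period $n$. By (K3), $(W\varepsilon)^\infty$ does not exceed the kneading sequence of $c_*$. The same is then true of $W*$, unless $W$ is a prefix of that sequence, which happens in $O(n)$ cases. In all other cases $c\in\mathcal C_n(c_*)$. Each center is obtained at most twice.
\end{proof}

\subsection{Interchangeable loops}

Let $\mathbf a$ be the word $12\dots q$. Then $G_{\mathbf a}(X)=x^qX$.

\begin{lemma}\label{L:loops}
There are a vertex $v$ of $\Gamma$ and an integer $j\ge1$ such that $\mathbf a$ and $\mathbf a^j0$ are labels of closed paths at $v$.
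\end{lemma}

\begin{proof}
Let $v$ be the Markov interval in $I_1$ with endpoint $\alpha_{c_*}$. The map $f^q$ fixes this point and sends $I_1$ homeomorphically onto $I_0\cup I_1$, following the word $\mathbf a$. So $f^q(v)\supseteq v$, which gives the first path.

The arcs $f^{qi}(v)$ cannot all lie in $I_1$, for then no path from $v$ would reach $I_0$. The first one which does not lie in $I_1$ contains $I_1$. Applying $f^q$ once more to $I_1$, we find $j$ such that every vertex in $I_0$ is reached from $v$ by a path with label $\mathbf a^j$.

Finally, $f(I_0)$ is a subarc of $I_0\cup I_1\cup I_2$ which starts at the outer end of $I_2$. If it were contained in $I_2$, every closed path would have length divisible by $q$, and $M$ would not be primitive. Hence $f(I_0)\supseteq v$, which gives the second path.
\end{proof}

We obtain two closed paths at $v$ of the same length $\ell=q(j+1)+1$, with labels $\mathbf y=\mathbf a^{j+1}0$ and $\mathbf y'=\mathbf a^j0\mathbf a$. They satisfy
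\begin{equation}\label{E:switch}
G_{\mathbf y}(X)=x^\ell X+2x,\qquad G_{\mathbf y'}(X)=x^\ell X+2x^{q+1}.
\end{equation}

Call a word $\mathbf i$ of length $n-1$ \emph{good} if $P^{\mathbf i}$ is, up to sign, a product of cyclotomic polynomials and one irreducible polynomial of degree greater than $n-n/(\log n)^6$.

\begin{proposition}\label{P:paths}
There is $\kappa>0$ such that, for large $n$, at most $\lambda_*^n\exp(-\kappa n/(\log n)^6)$ paths of length $n-1$ in $\Gamma$ have a label which is not good.
\end{proposition}

\begin{proof}
Cut each path into consecutive blocks of length $\ell$ and a shorter remainder. Call a block \emph{free} if it is one of the two closed paths above.

Give a path the weight $2^{-r}$, where $r$ is its number of free blocks. The total weight is computed from powers of the matrix obtained from $M^\ell$ by subtracting $1$ from the $(v,v)$ entry. By the Perron--Frobenius theorem, this matrix has spectral radius less than $\lambda_*^\ell$. So the total weight is $O(\rho^n)$ for some $\rho<\lambda_*$. Choose $\delta>0$ with $2^\delta\rho<\lambda_*$. Then only $O((2^\delta\rho)^n)$ paths have fewer than $\delta n$ free blocks, and we may discard them.

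Partition the other paths into classes, putting two paths in the same class if they differ only by exchanging the two closed paths in some free blocks. By \eqref{E:switch}, an exchange in a block which is followed by $t-1$ further edges changes $P^{\mathbf i}$ by
$$\pm2x^t(x^q-1).$$
Here $1\le t\le n-\ell$. The sign does not depend on the choices in the other free blocks, because the two maps in \eqref{E:switch} have the same linear part. In each free block, let $\omega_t=1$ denote the choice which adds $2x^t(x^q-1)$ to the monic one of $\pm P^{\mathbf i}$. The monic polynomials of the class then form a $(q,\delta)$-family with $w=x^q-1$.

All irreducible factors of $w$ are cyclotomic, and there are $O(\lambda_*^n)$ paths in total. The proposition follows by applying Theorem \ref{T:random} to each class.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:vein}]
By Lemma \ref{L:centers} and Proposition \ref{P:paths}, the word $\mathbf i(c)$ is good for all but a proportion $O(n\exp(-\kappa n/(\log n)^6))$ of $\mathcal C_n(c_*)$. We absorb the factor $n$ by decreasing $\kappa$, and we also discard the center of zero entropy, if there is one.

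For each remaining $c$, let $F$ be the large irreducible factor of $P^{\mathbf i(c)}$. By Theorem \ref{T:LTW}, every eigenvalue of $M_c$ of modulus greater than $1$ is a root of $F$. This applies to $\lambda(c)$, which proves (2). If a nonzero eigenvalue is not a root of unity, then by Kronecker's theorem it has a conjugate of modulus greater than $1$. That conjugate is again an eigenvalue, so both are roots of $F$. This proves (1).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Cyclotomic factors for real parameters}\label{S:real}

For a real center $c$ of period $n$, the kneading polynomial is
$$K_c(x)=\sum_{j=0}^{n-1}\theta_jx^j,\qquad\theta_j=\prod_{i=1}^j\operatorname{sgn}f_c^i(0).$$
If $\lambda(c)>1$, then $1/\lambda(c)$ is a root of $K_c$ \cite{MT88}. The sign changes of $(\theta_j)$ are the ones in the kneading sequence $W*$, so $K_c$ determines $c$.

Kneading polynomials make up a proportion of order only $1/n$ of the polynomials with coefficients $\pm1$, so Lemma \ref{L:cyclo} cannot be applied to them directly. We recover the missing factor $n$ by rotating the coefficients.

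\begin{proof}[Proof of Theorem \ref{T:real}]
By Lemma \ref{L:centers} with $q=2$ and $c_*=-2$, there are at least $\kappa2^n/n$ real centers of period $n$. Let $\mathcal L$ be the set of the $2^n$ polynomials of degree $n-1$ with coefficients $\pm1$. Up to sign, $\mathcal L$ is a union of four $(1,\frac12)$-families with $w=1$. By Theorem \ref{T:random}, the number of elements of $\mathcal L$ which are reducible and have no cyclotomic factor is $O(2^n/n^2)$. At most one center has $\lambda(c)=1$. It remains to count the centers with $K_c(\zeta)=0$ for some root of unity $\zeta$.

We have $(x-1)K_c(x)\equiv x^n-1\pmod2$, so $(\zeta^n-1)/2$ is an algebraic integer. All its conjugates have modulus at most $1$. Taking the norm, we see that it is zero or has modulus $1$. Hence $\eta=\zeta^n$ equals $\pm1$.

Extend $(\theta_j)$ by the rule $\theta_{j+n}=\eta\theta_j$. Then $\theta_j\zeta^j$ has period $n$ in $j$. So $\zeta$ is a root of each of the polynomials
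$$K_{c,r}(x)=\sum_{j=0}^{n-1}\theta_{r+j}x^j\in\mathcal L,\qquad0\le r<n .$$
The sign changes of the extended sequence form $(W0)^\infty$ or $(W1)^\infty$, which is maximal by (K2). Discarding $O(2^{n/2})$ centers, we may assume that this sequence has exact period $n$. The pair $(\eta,K_{c,r})$ determines its shift by $r$. By maximality, the pair then determines $W$ and $r$, and hence also $c$.

Each remaining center thus accounts for $n$ distinct pairs $(\eta,K)$, where $K\in\mathcal L$ has a cyclotomic factor, and different centers account for different pairs. By Lemma \ref{L:cyclo}, there are $O(2^nn^{-1/2}(\log n)^2)$ such pairs. Therefore $K_c$ is reducible for only $O(2^nn^{-3/2}(\log n)^2)$ centers. For the others with $\lambda(c)>1$, the number $1/\lambda(c)$ is a root of an irreducible polynomial of degree $n-1$, and so $\lambda(c)$ has degree $n-1$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
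\begin{thebibliography}{BDLW21}

\bibitem[BD88]{BD88} B.~Branner and A.~Douady. Surgery on complex polynomials. In \emph{Holomorphic dynamics (Mexico, 1986)}, Lecture Notes in Math. 1345, 11--72. Springer, 1988.

\bibitem[BDLW21]{BDLW21} H.~Bray, D.~Davis, K.~Lindsey and C.~Wu. The shape of Thurston's Master Teapot. \emph{Adv. Math.}, 377:107481, 2021.

\bibitem[BHKP]{BHKP} L.~Bary-Soroker, D.~Hokken, G.~Kozma and B.~Poonen. Irreducibility of Littlewood polynomials of special degrees. Preprint, 2023.

\bibitem[BKK23]{BKK23} L.~Bary-Soroker, D.~Koukoulopoulos and G.~Kozma. Irreducibility of random polynomials: general measures. \emph{Invent. Math.}, 233:1041--1120, 2023.

\bibitem[BV19]{BV19} E.~Breuillard and P.~Varj\'u. Irreducibility of random polynomials of large degree. \emph{Acta Math.}, 223:195--249, 2019.

\bibitem[CE80]{CE80} P.~Collet and J.-P.~Eckmann. \emph{Iterated maps on the interval as dynamical systems}. Birkh\"auser, 1980.

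\bibitem[Dob79]{Dob79} E.~Dobrowolski. On a question of Lehmer and the number of irreducible factors of a polynomial. \emph{Acta Arith.}, 34:391--401, 1979.

\bibitem[Erd45]{Erd45} P.~Erd\H{o}s. On a lemma of Littlewood and Offord. \emph{Bull. Amer. Math. Soc.}, 51:898--902, 1945.

\bibitem[FS99]{FS99} M.~Filaseta and J.~Solan. An extension of a theorem of Ljunggren. \emph{Math. Scand.}, 84:5--10, 1999.

\bibitem[Gow01]{Gow01} W.~T.~Gowers. A new proof of Szemer\'edi's theorem. \emph{Geom. Funct. Anal.}, 11:465--588, 2001.

\bibitem[Kon99]{Kon99} S.~V.~Konyagin. On the number of irreducible polynomials with $0,1$ coefficients. \emph{Acta Arith.}, 88:333--350, 1999.

\bibitem[Lju60]{Lju60} W.~Ljunggren. On the irreducibility of certain trinomials and quadrinomials. \emph{Math. Scand.}, 8:65--70, 1960.

\bibitem[LTW]{LTW} K.~Lindsey, G.~Tiozzo and C.~Wu. Master Teapots and entropy algorithms for the Mandelbrot set. arXiv:2112.14590.

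\bibitem[LW19]{LW19} K.~Lindsey and C.~Wu. A characterization of Thurston's Master Teapot. arXiv:1909.10675.

\bibitem[Mah64]{Mah64} K.~Mahler. An inequality for the discriminant of a polynomial. \emph{Michigan Math. J.}, 11:257--262, 1964.

\bibitem[MT88]{MT88} J.~Milnor and W.~Thurston. On iterated maps of the interval. In \emph{Dynamical systems}, Lecture Notes in Math. 1342, 465--563. Springer, 1988.

\bibitem[OP93]{OP93} A.~Odlyzko and B.~Poonen. Zeros of polynomials with $0,1$ coefficients. \emph{Enseign. Math.}, 39:317--348, 1993.

\bibitem[Rot53]{Rot53} K.~F.~Roth. On certain sets of integers. \emph{J. London Math. Soc.}, 28:104--109, 1953.

\bibitem[Thu14]{Thu14} W.~Thurston. Entropy in dimension one. In \emph{Frontiers in complex dynamics}, Princeton Math. Ser. 51, 339--384. Princeton Univ. Press, 2014.

\bibitem[Tio20]{Tio20} G.~Tiozzo. Galois conjugates of entropies of real unimodal maps. \emph{Int. Math. Res. Not. IMRN}, 2020:607--640, 2020.

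\bibitem[Wu26]{Wu26} C.~Wu. Thurston's teapots and graph directed systems. arXiv:2602.02278.

\end{thebibliography}

\end{document}
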